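\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\medskip}

\title{Large vortex solutions of the 1D compressible Navier--Stokes equations with degenerate viscosity: existence, uniqueness with vacuum, and cavitation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional compressible Navier--Stokes equations with viscosity $\rho^\alpha$ and pressure $\rho^\gamma$. Haspot constructed global weak solutions of infinite energy when the effective velocity is in $L^2$, the density is positive with small total variation, and the momentum is a small measure. We prove global existence for all $\alpha>0$ and $\gamma>1$ with no smallness, no bound on the variation and no lower bound on the density. When $\gamma\geq2\alpha$ or $\gamma=\alpha$, which covers every $\alpha\leq\frac12$ and the viscous shallow water system, we prove that weak solutions are unique even in the presence of vacuum. This also applies to the usual Bresch--Desjardins solutions of finite energy. Finally, for $\frac12<\alpha\leq\gamma$ we show that an interval of vacuum can open in finite time from $H^1$ data with strictly positive density.
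\end{abstract}

\section{Introduction}
This paper concerns weak solutions on $\R^+\times\R$ of the isentropic Navier--Stokes system
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\p_x(\rho u)=0,\\
\p_t(\rho u)+\p_x(\rho u^2)-\p_x(\mu(\rho)\p_xu)+\p_xP(\rho)=0.
\end{cases}
\end{equation}
The density $\rho\geq0$ tends to a constant $\bar\rho>0$ at infinity, $u$ is the velocity, and $\mu(\rho)$ and $P(\rho)$ are positive multiples of $\rho^\alpha$ and $\rho^\gamma$, with $\alpha>0$ and $\gamma>1$. A gas of hard spheres corresponds to $\alpha=\frac{\gamma-1}2$, and the viscous shallow water system \cite{GP} to $(\alpha,\gamma)=(1,2)$. After rescaling $\rho$, $t$ and $x$ we may and do assume that
$$\bar\rho=1,\qquad \mu(\rho)=\alpha\rho^\alpha,\qquad P(\rho)=\rho^\gamma .$$

Global strong solutions with positive density go back to Kanel \cite{Ka}. For $H^1$ data they were obtained by Mellet and Vasseur \cite{MV} when $\alpha<\frac12$. Haspot \cite{H2} treated $\frac12<\alpha\leq1$, $\gamma>\alpha+\frac12$ when the initial density is also Lipschitz. Larger exponents were reached by Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP} and by Burtea and Haspot \cite{BH1}, under one-sided conditions on the data. We refer to Pescatore \cite{Pe} for a recent account of the criteria which exclude vacuum.

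For rough data and constant viscosity, see Hoff \cite{Ho} and \cite{CHN,CHHN}, as well as the uniqueness and non-uniqueness theorems of Li, Qu and Zhang \cite{LQZ}. Burtea and Haspot \cite{BH2} obtained unique global solutions of finite energy for degenerate viscosities and discontinuous densities bounded away from zero. Danchin \cite{Da} proved well-posedness in critical Besov spaces, globally for small data.

When the viscosity degenerates and vacuum is allowed, global weak solutions with finite energy and finite Bresch--Desjardins (BD) entropy \cite{BD} were constructed for $\alpha>\frac12$ by Li, Li and Xin \cite{LLX} and by Jiu and Xin \cite{JX}. A weak-strong uniqueness theorem is proved in \cite{H3}. To our knowledge it was not known whether two such weak solutions with the same data must coincide, nor whether vacuum can appear if it is absent initially.

The BD entropy is the energy of the effective velocity $v=u+\mu(\rho)\rho^{-2}\p_x\rho$, in terms of which (\ref{NS}) reads
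\begin{equation}\label{NSv}
\p_t\rho+\p_x(\rho u)=0,\qquad \p_t(\rho v)+\p_x(\rho uv+\rho^\gamma)=0,\qquad \rho(v-u)=\p_x\rho^\alpha .
\end{equation}
Our starting point is the work of Haspot \cite{H}. He observed that $v_0$ can be in $L^2$ while the density has jumps and the momentum contains Dirac masses, and that the jumps are then smoothed out at once. His theorem requires small data, and he asked whether this can be avoided. We show that it can, and we answer the two questions above in large ranges of exponents.

Our main tool is a scalar form of (\ref{NS}) which remains valid in vacuum. If $y$ is the mass coordinate, the position of the particle $y$ is $\p_y\Psi(t,y)$, where $\Psi$ is convex in $y$ and satisfies
\begin{equation}\label{scalar}
\p_t\Psi+(\p_{yy}\Psi)^{-\alpha}+\int_0^t(\p_{yy}\Psi)^{-\gamma}ds=V_0(y).
\end{equation}
Without the integral this equation has a comparison principle. The integral is of the same order in $y$, but we can control it once we know that $\rho^\alpha$ has locally bounded variation along each trajectory. We prove this for every weak solution, by comparing $\Psi$ with itself at three different times.

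Several ingredients are borrowed. Maximum principles for a primitive of the velocity were used in viscoelasticity by Andrews \cite{An} and Pego \cite{Pg}, and uniqueness through potentials is classical for the porous medium equation \cite{Pi}. Our one-sided estimate is of Aronson--B\'enilan type \cite{AB}. Its proof combines the time dilations of B\'enilan and Crandall \cite{BC} with a three-point maximum principle in the spirit of Korevaar \cite{Ko}. For smooth positive solutions, a maximum principle for the stress appears in \cite{CDNP}.

\section{Main results}
Throughout the paper the initial density $\rho_0$ and momentum $m_0$ satisfy
\begin{equation}\label{data}
0\leq\rho_0\in L^\infty(\R),\quad \rho_0-1\in L^2(\R),\quad m_0=\rho_0v_0-\p_x\rho_0^\alpha,\quad \sqrt{\rho_0}\,v_0\in L^2(\R).
\end{equation}
We write $L^p$ for $L^p(\R)$ and $\cM$ for the space of finite measures. We denote by $\eta_\delta$ a standard mollifier in space, supported in $[-\delta,\delta]$. We first recall the theorem that we improve.

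\begin{theorem}[Haspot \cite{H}]\label{thH}
Let $\alpha>0$, $\alpha\neq\frac12$, $\gamma>1$ and $\gamma\geq\max(\alpha,2\alpha-1)$. Assume (\ref{data}), that $\inf\rho_0>0$, and that $\|\p_x\rho_0^\alpha\|_{\cM}+\|m_0\|_{\cM}$ is small enough. Then (\ref{NS}) has a global weak solution with bounded density such that $\|\sqrt\rho\,v(t)\|_{L^2}\leq C$ and $\|\sqrt\rho\,u(t)\|_{L^2}\leq C(1+t^{-1/2})$.
\end{theorem}

\begin{definition}\label{def}
A pair $(\rho,u)$ is a weak solution on $[0,T]$ if:
\begin{itemize}
\item[(a)] $0\leq\rho\in L^\infty((0,T)\times\R)$ and $\rho-1\in L^\infty(0,T;L^2)$;
\item[(b)] $\p_x\rho^\alpha=\rho(v-u)$ for some function $v$, and for every $t_0\in(0,T)$
$$\sqrt\rho\,u,\ \sqrt\rho\,v\in L^2(0,T;L^2)\cap L^\infty(t_0,T;L^2);$$
\item[(c)] the equations (\ref{NS}), with data $(\rho_0,m_0)$, hold against test functions in $C_c^\infty([0,T)\times\R)$, where $\mu(\rho)\p_xu$ stands for
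$$S=\alpha\,\p_x(\rho^\alpha u)-\alpha\,\rho u(v-u).$$
\end{itemize}
It is a global weak solution if this holds for every $T>0$.
\end{definition}
The expression $S$ is the usual one, $\p_x(\mu(\rho)u)-u\,\p_x\mu(\rho)$, and it makes sense by Lemma \ref{lreg} below. The values of $u$ and $v$ on $\{\rho=0\}$ play no role. For $\alpha\neq\frac12$, the function $\sqrt\rho(v-u)$ is a constant multiple of $\p_x\rho^{\alpha-1/2}$. The class therefore contains the solutions of \cite{H}, and the solutions with bounded density, energy and BD entropy, such as those of \cite{JX} with $\bar\rho>0$. No energy inequality is required.

\begin{theorem}\label{thE}
Let $\alpha>0$ and $\gamma>1$. For all data satisfying (\ref{data}) there is a global weak solution. Its density is continuous on $(0,\infty)\times\R$, and for almost every $t>0$
\begin{equation}\label{est}
\begin{cases}
\|\rho(t)\|_{L^\infty}+\|\rho(t)-1\|_{L^2}+\|\sqrt\rho\,v(t)\|_{L^2}\leq C,\\[1mm]
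\|\sqrt\rho\,u(t)\|_{L^2}+\|\p_x\rho^\alpha(t)\|_{L^2}\leq C(1+t^{-1/2}),\\[1mm]
\displaystyle\int_0^\infty\!\!\int_\R|\p_x\rho^{\frac{\gamma+\alpha-1}2}|^2dxds+\iint_{\{\rho>0\}}\min(s,1)\rho^\alpha|\p_xu|^2dxds\leq C.
\end{cases}
\end{equation}
Here $C$ depends only on $\alpha$, $\gamma$ and an upper bound for the three norms in (\ref{data}). Moreover:
\begin{itemize}
\item[(i)] if $\alpha\leq\frac12$, then $\rho$ is bounded away from zero on $[t_0,\infty)\times\R$ for every $t_0>0$;
\item[(ii)] if $\inf\rho_0>0$, then $\rho$ is bounded away from zero on $[0,t_0]\times\R$ for some $t_0>0$;
\item[(iii)] if $\gamma\geq\alpha$, $\p_x\rho_0^\alpha\in\cM$ and $\rho_0v_0\in L^1$, then for almost every $t$
$$\|\rho u(t)\|_{L^1}+\|\rho v(t)\|_{L^1}\leq e^{Ct}\big(2\|\rho_0v_0\|_{L^1}+\|\p_x\rho_0^\alpha\|_{\cM}\big).$$
\end{itemize}
\end{theorem}

\begin{remark}
Of the hypotheses of Theorem \ref{thH}, only $\alpha>0$, $\gamma>1$ and (\ref{data}) remain. The density may have large jumps, infinite variation and intervals of vacuum, and $m_0$ need not be a measure.
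\end{remark}

\begin{theorem}\label{thU}
Let $\alpha>0$ and $\gamma>1$, with $\gamma\geq2\alpha$ or $\gamma=\alpha$. Two weak solutions on $[0,T]$ with the same data (\ref{data}) have the same density and the same momentum. For the other exponents the conclusion holds if both densities are bounded away from zero.
\end{theorem}

\begin{remark}
The Cauchy problem thus has exactly one global weak solution for all $\alpha\leq\frac12$, for hard spheres, and for the shallow water system with dry regions. We do not know whether uniqueness survives in the presence of vacuum when $\gamma<2\alpha$ and $\gamma\neq\alpha$.
\end{remark}

The last theorem shows that vacuum cannot be avoided by assuming $\inf\rho_0>0$.

\begin{theorem}\label{thV}
Let $2\leq q\leq\infty$, $\gamma>1$ and $1-\frac1q<\alpha\leq\gamma$. There are data $(\rho_0,\rho_0u_0)$, with $\inf\rho_0>0$, $\rho_0-1\in W^{1,q}(\R)$ compactly supported and $u_0\in C_c^\infty(\R)$, a global weak solution with these data, and times $0<t_1<t_2$ such that
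$$\rho(t,x)=0\qquad\mbox{for }t_1\leq t\leq t_2,\quad|x|\leq t-t_1 .$$
No weak solution with these data has a density bounded away from zero on $[0,t_2]\times\R$.
\end{theorem}

\begin{remark}
The case $q=2$ shows that the threshold $\alpha=\frac12$ in \cite{MV} and in Theorem \ref{thE}(i) is sharp. The case $q=\infty$ shows that the threshold $\alpha=1$ in \cite{H2} is sharp. For the shallow water system, the hypothesis $\p_x\rho_0\in L^\infty$ of \cite{H2} cannot be replaced by $\p_x\rho_0\in L^q$ for any finite $q$. Our data do not satisfy the condition $\p_xv_0\leq C$ of \cite{BH1}.
\end{remark}

We now give three lemmas which lead from Definition \ref{def} to (\ref{scalar}). In the first two we assume only (a), (b) and the mass equation with datum $\rho_0$.

\begin{lemma}\label{lreg}
The density is uniformly continuous on $[t_0,T]\times\R$ for every $t_0>0$, and $\rho(t,x)\to1$ as $|x|\to\infty$ for $t>0$. If $\alpha\leq\frac12$, then $\inf\rho(t,\cdot)$ is at least a positive constant depending only on bounds for $\|\rho(t)-1\|_{L^2}$ and $\|\sqrt\rho(v-u)(t)\|_{L^2}$. For all $\alpha>0$ we have $\rho^\alpha u\in L^1(0,T;L^2)$, and in the weak sense
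\begin{equation}\label{ren}
\p_t\rho^\alpha+\rho u(v-u)+S=0,\qquad\rho^\alpha|_{t=0}=\rho_0^\alpha .
\end{equation}
\end{lemma}
\begin{proof}
We have $\rho(t)=\rho_0-\p_x\int_0^t\rho u\,ds$. Hence $\rho-1$ is weakly continuous in $L^2$, and each $\eta_\delta*\rho$ is uniformly continuous. By (b), the functions $\rho(t,\cdot)$, $t\geq t_0$, have a common modulus of continuity, so $\eta_\delta*\rho\to\rho$ uniformly for $t\geq t_0$. Together with (a), this proves the first assertion.

Let $\alpha<\frac12$. On $\{\rho>0\}$ we have $|\p_x\rho^{\alpha-1/2}|=C\sqrt\rho\,|v-u|$. Every $x$ lies within distance $4\|\rho(t)-1\|_{L^2}^2$ of a point where $\rho\geq\frac12$. Integrating from that point, we see that $\rho(t,\cdot)$ does not vanish and that
$$\|\rho^{\alpha-1/2}(t)\|_{L^\infty}\leq C\big(1+\|\sqrt\rho(v-u)(t)\|_{L^2}\big).$$
This gives the lower bound and $\rho^\alpha u\in L^1(0,T;L^2)$. For $\alpha=\frac12$ the lower bound follows in the same way from $\log\rho$. For $\alpha\geq\frac12$ the integrability of $\rho^\alpha u$ is clear.

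Let $\beta\in C^2([0,\infty))$ vanish near $0$. Then, for $t>0$,
$$\p_t\beta(\rho)+\p_x(\beta'(\rho)\rho u)=\beta''(\rho)\,\rho u\,\p_x\rho .$$
Indeed, on the open set $\{\rho>0\}$ both $\rho u$ and $\p_x\rho$ are in $L^2_{loc}$, so the identity follows by mollifying the mass equation, and near $\{\rho=0\}$ all the terms vanish. Take $\beta'(s)=\alpha s^{\alpha-1}\xi(s/\e)$, with $\xi$ smooth, $\xi=0$ on $[0,1]$ and $\xi=1$ on $[2,\infty)$. The right-hand side becomes
$$\big[(\alpha-1)\xi(\rho/\e)+(\rho/\e)\xi'(\rho/\e)\big]\rho u(v-u).$$
Dominated convergence as $\e\to0$ gives the equation in (\ref{ren}) for $t>0$.

This equation shows that $\rho^\alpha(t)$ has a limit in distributions as $t\to0$. To identify it, write
$$\int(\rho^\alpha(t)-1)(\rho(t)-\rho_0)\,dx=\int\p_x\rho^\alpha(t)\int_0^t\rho u\,ds\,dx\leq C\sqrt t\,\|\p_x\rho^\alpha(t)\|_{L^2}.$$
Since $\p_x\rho^\alpha\in L^2(0,T;L^2)$, the right-hand side tends to $0$ along some sequence $t_j\to0$. Weak continuity gives $\int(\rho_0^\alpha-1)(\rho(t)-\rho_0)\,dx\to0$. Therefore $\int(\rho^\alpha(t_j)-\rho_0^\alpha)(\rho(t_j)-\rho_0)\,dx\to0$, so $\rho(t_j)\to\rho_0$ in measure, and the limit is $\rho_0^\alpha$.
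\end{proof}

Define the mass coordinate and its generalized inverse by
$$Y(t,x)=\int_0^x\rho_0\,dx'-\int_0^t\rho u(s,x)\,ds,\qquad X(t,y)=\inf\{x:Y(t,x)\geq y\}.$$
Then $\p_xY=\rho$ and $\p_tY=-\rho u$. The function $Y-Y(0,\cdot)$ is in $C([0,T];L^2)$ and is uniformly Lipschitz in $x$. So $Y$ is continuous, and it tends to $\pm\infty$ as $x\to\pm\infty$, uniformly in $t$. The map $Y(t,\cdot)$ sends $\rho\,dx$ to $dy$. Thus, writing $\tilde f(t,y)=f(t,X(t,y))$,
\begin{equation}\label{cv}
\int\rho f\,\psi(Y)\,dx=\int\tilde f\psi\,dy,\qquad\|\tilde f(t)\|_{L^2}=\|\sqrt\rho f(t)\|_{L^2}.
\end{equation}
In particular, for continuous $F$, the identity $\p_x[F(Y)]=\rho f$ is equivalent to $\p_yF=\tilde f$.

For $t>0$ put $r=\tilde\rho$. The density vanishes on every nontrivial closed interval on which $Y(t,\cdot)$ is constant, so $\rho(t,x)=r(t,Y(t,x))$ for all $x$. Since $(t,x)\mapsto(t,Y)$ is continuous, proper and onto, $r$ is continuous on $(0,T]\times\R$. Also $r(t,y)\to1$ as $|y|\to\infty$. We set
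$$w=r^\alpha,\quad p=r^\gamma,\quad Q(t,y)=\int_0^tp(s,y)\,ds,\quad V_0(y)=\int_0^y\tilde v_0,\quad V=V_0-Q .$$
By (b), $\p_yw=\tilde v-\tilde u$.

\begin{lemma}\label{leq}
The momentum equation with datum $m_0$ holds if and only if
\begin{equation}\label{pot}
\rho v=\p_x\big[V(t,Y(t,x))\big],\qquad\mbox{that is,}\qquad\tilde v=\p_yV .
\end{equation}
\end{lemma}
\begin{proof}
Add the $x$-derivative of (\ref{ren}) to the momentum equation. This shows that the latter is equivalent to the second equation of (\ref{NSv}) with datum $\rho_0v_0$.

Suppose that this equation holds, and let $\psi\in C_c^\infty([0,T)\times\R)$. The function $\phi=\psi(t,Y)$ is continuous and compactly supported, with $\p_t\phi\in L^2$ and $\p_x\phi\in L^\infty$. Since $\rho v\in L^2$ and $\rho uv+\rho^\gamma\in L^1_{loc}$, mollification shows that $\phi$ is an admissible test function. The two terms $\rho^2uv\,\p_y\psi$ cancel, and (\ref{cv}) leaves
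$$\iint(\tilde v\,\p_t\psi+p\,\p_y\psi)\,dydt+\int\tilde v_0\,\psi(0,\cdot)\,dy=0 .$$
This is (\ref{pot}).

Conversely, assume (\ref{pot}). The chain rule gives
$$\p_t\big[(\eta_\delta*V)(t,Y)\big]=-(\eta_\delta*p)(t,Y)-\rho u\,(\eta_\delta*\tilde v)(t,Y).$$
As $\delta\to0$, $(\eta_\delta*p)(t,Y)\to\rho^\gamma$ pointwise and boundedly, and $\sqrt\rho\,(\eta_\delta*\tilde v)(t,Y)\to\sqrt\rho\,v$ in $L^2(0,T;L^2)$ by (\ref{cv}). So $N=V(t,Y)$ satisfies $\p_tN=-\rho^\gamma-\rho uv$. Moreover $\p_xN=\rho v$, $N$ is continuous up to $t=0$, and $\p_xN(0,\cdot)=\rho_0v_0$. Differentiating in $x$ gives the equation for $\rho v$ with its datum.
\end{proof}

For a weak solution we define
\begin{equation}\label{Psi}
\Psi(t,y)=\int_0^yX(0,z)\,dz+tV_0(y)-A(t,y),\qquad A(t,y)=\int_0^t(w+Q)(s,y)\,ds .
\end{equation}
This function is continuous on $[0,T]\times\R$, and $\p_t\Psi=V_0-Q-w$ for $t>0$. By dominated convergence,
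\begin{equation}\label{inf}
A(t,y)\to t+t^2/2\quad\mbox{as }|y|\to\infty,\mbox{ uniformly in }t\in[0,T].
\end{equation}

\begin{lemma}\label{lPsi}
For each $t$ the function $\Psi(t,\cdot)$ is convex and $\p_y\Psi=X$. For $t>0$ it is $C^2$ on $\{r>0\}$, where $\p_{yy}\Psi=1/r$.

Let $f_1,f_2,f_3$ be the functions $\Psi(t,\cdot)$ of any weak solutions at any positive times, let $r_1,r_2,r_3$ be the corresponding densities, and let $0<\lambda<1$. If $\lambda f_1+(1-\lambda)f_2-f_3$ has a local maximum at $y$, then, with the convention $1/0=\infty$,
\begin{equation}\label{touch}
\frac\lambda{r_1(y)}+\frac{1-\lambda}{r_2(y)}\leq\frac1{r_3(y)} .
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi\in C_c^\infty(\R)$ and $\Theta'=\psi$. By Fubini's theorem and (\ref{cv}),
$$\int\psi\,(X(t,y)-X(0,y))\,dy=\int\big(\Theta(Y(0,x))-\Theta(Y(t,x))\big)dx=\int_0^t\!\!\int\psi\,\tilde u\,dyds .$$
Since $\tilde u=\p_y(V-w)$, we get $\p_y\Psi=X$, which is nondecreasing. Near a point where $\rho>0$ the map $Y(t,\cdot)$ is a $C^1$ diffeomorphism, and this gives $\p_{yy}\Psi=1/r$.

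If $r(t,\cdot)\leq R$ on $[y_1,y_2]$, then
$$y_2-y_1=\int_{X(t,y_1)}^{X(t,y_2)}\rho\,dx\leq R\,(X(t,y_2)-X(t,y_1)).$$
So $\p_{yy}\Psi\geq1/R$ in distributions on any interval where $r\leq R$. Suppose that (\ref{touch}) fails. Then $r_3(y)>0$, and there are $R_1>r_1(y)$ and $R_2>r_2(y)$ with $\lambda/R_1+(1-\lambda)/R_2>1/r_3(y)$. By continuity of the $r_i$, the function $\lambda f_1+(1-\lambda)f_2-f_3$ is strictly convex near $y$, so it has no local maximum there.
\end{proof}

Theorem \ref{thE} is proved in Section \ref{sE}, Theorem \ref{thU} in Section \ref{sU}, and Theorem \ref{thV} in Section \ref{sV}.

\section{Proof of Theorem \ref{thE}}\label{sE}
We use the following special case of the theorem of Mellet and Vasseur \cite{MV}. \emph{Let $\gamma>1$, and let the viscosity be smooth and bounded above and below by positive constants. If $\rho_0-1,u_0\in H^1$ and $\inf\rho_0>0$, then (\ref{NS}) has a global strong solution such that, for every $T$, $\rho$ and $1/\rho$ are bounded on $(0,T)\times\R$, $\rho-1\in L^\infty(0,T;H^1)$ and $u\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$.}

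Choose such a viscosity $\mu_n$, nondecreasing, with $\mu_n(s)=\alpha s^\alpha$ on $[\frac1n,n]$ and $\mu_n(s)\geq\alpha s^\alpha$ on $[0,\frac1n]$. The function $W_n(s)=1+\int_1^s\mu_n(z)\,dz/z$ is increasing and equals $s^\alpha$ on $[\frac1n,n]$. Define
$$(\rho_0^n)^\alpha=\eta_{1/n}*\max(\rho_0,\tfrac1n)^\alpha,\qquad\sqrt{\rho_0^n}\,v_0^n=g_n,\qquad\rho_0^nu_0^n=\rho_0^nv_0^n-\p_x(\rho_0^n)^\alpha ,$$
where $g_n\in C_c^\infty(\R)$ tends to $\sqrt{\rho_0}\,v_0$ in $L^2$. In case (iii) we have $\sqrt{\rho_0}\,v_0\in L^1$, because $\{\rho_0<\frac12\}$ has finite measure, and we also require convergence in $L^1$. Then $\frac1n\leq\rho_0^n\leq\|\rho_0\|_{L^\infty}$, the sequence $\rho_0^n-1$ is bounded in $L^2$, and $\rho_0^n\to\rho_0$ in $L^1_{loc}$. Let $(\rho_n,u_n)$ be the corresponding strong solutions. We always take $n$ large, and constants do not depend on $n$ unless we say so.

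\subsection{Uniform estimates}
In this subsection we work in the mass coordinate of $(\rho_n,u_n)$, and we drop the tildes and the index $n$ from the unknowns. With $\tau=1/r$, $w=W_n(r)$, $\nu=r\mu_n(r)$ and $v=u+w_y$, the equations are
\begin{equation}\label{lag}
\tau_t=u_y,\qquad u_t+p_y=(\nu u_y)_y,\qquad w_t=-\nu u_y,\qquad v_t=-p_y .
\end{equation}

\subsubsection*{BD entropy and gain of energy}
Consider the nonnegative functions
$$e(\tau)=\int_1^\tau(1-s^{-\gamma})\,ds,\qquad H(\tau)=\int_1^\tau(1-W_n(1/s))\,ds .$$
From (\ref{lag}) we obtain
\begin{align}
\frac d{dt}\int\Big(\frac{u^2}2+e\Big)dy&=-\int\nu u_y^2\,dy,\label{e1}\\
\frac d{dt}\int\Big(\frac{v^2}2+e\Big)dy&=-\int p_yw_y\,dy\leq0,\label{e2}\\
\frac d{dt}\int H\,dy=\int(v-u)u\,dy&\leq\frac12\int v^2dy-\frac12\int u^2dy .\label{e3}
\end{align}
These are the energy, the BD entropy, and the usual entropy of the diffusion equation $\p_t\rho-\p_{xx}\rho^\alpha=-\p_x(\rho v)$. The last one also occurs in the study of friction, see \cite{Pe}. It bounds the velocity without using a lower bound on the density, and this is what removes the smallness assumption of \cite{H}.

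For bounded $\rho$, the quantity $\rho\,e(1/\rho)$ is comparable to $(\rho-1)^2$. Also $\rho H(1/\rho)\leq C(\rho-1)^2$ for $\frac1n\leq\rho\leq\|\rho_0\|_{L^\infty}$, since $H$ vanishes to second order at $1$ and $H(\tau)\leq\tau$ on $[1,n]$. As $dy=\rho\,dx$, the functionals in (\ref{e2}) and (\ref{e3}) are bounded at $t=0$. Hence
\begin{equation}\label{b1}
\sup_t\int(v^2+e)\,dy+\int_0^\infty\!\!\int p_yw_y\,dyds\leq C,\qquad\int_0^t\!\!\int u^2dyds\leq C(1+t).
\end{equation}
The energy $E=\int(u^2/2+e)\,dy$ is nonincreasing, so $tE(t)\leq\int_0^tE\leq C(1+t)$. Multiplying (\ref{e1}) by $\min(t,1)$, as in \cite{Ho,H}, also bounds the dissipation. Thus
\begin{equation}\label{b2}
\|u(t)\|_{L^2}+\|w_y(t)\|_{L^2}\leq C(1+t^{-1/2}),\qquad\int_0^\infty\!\!\int\min(s,1)\,\nu u_y^2\,dyds\leq C .
\end{equation}

\subsubsection*{Bounds on the density for small times}
Let $w_-=\inf\rho_0^\alpha\leq1$ and $w_+=\sup\rho_0^\alpha\geq1$, and fix $0<\e<\frac14$. Put $\bar v=\eta_\delta*v(0,\cdot)$ and $B=V_0-\eta_\delta*V_0\in H^1$, where $V_0'=v(0,\cdot)$. We have $\|B\|_{L^\infty}\leq C\sqrt\delta$, and we choose $\delta$ so that this is at most $\e$. Then $\|\bar v_y\|_{L^\infty}\leq C_\e$. The function
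$$F=w-1-B+\int_0^t(p-1)\,ds\in L^\infty(0,T;H^1)$$
satisfies $F_y=\bar v-u$, and therefore
$$F_t-\nu F_{yy}=-\nu\bar v_y+p-1 .$$
As long as $w\leq w_++1$, the right-hand side is bounded by some $C_\e$. On this time interval let $G=(F-(w_+-1+\e)-C_\e t)_+$, which vanishes at $t=0$. Then
$$\frac12\frac d{dt}\|G\|_{L^2}^2+\int\nu G_y^2\,dy\leq\int|\nu_yGG_y|\,dy\leq C\|\nu_y\|_{L^2}\|G\|_{L^2}^{1/2}\|G_y\|_{L^2}^{3/2}.$$
For fixed $n$, $\nu$ is bounded below and $\nu_y\in L^\infty(0,T;L^2)$, so the inequalities of Young and Gronwall give $G=0$. In the same way $F\geq w_--1-\e-C_\e t$. With a larger $C_\e$ we deduce
$$w_--2\e-C_\e t\leq w\leq w_++2\e+C_\e t .$$
Since $w$ is continuous in time with values in $L^\infty$, there is $t_\e>0$ independent of $n$ such that
\begin{equation}\label{b3}
w_--3\e\leq w\leq w_++3\e\qquad\mbox{on }[0,t_\e]\times\R .
\end{equation}

\subsubsection*{Upper bound on the density for all times}
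By (\ref{b1}), the set $\{y:r(t,y)>2\}$ has measure at most $C$. Hence $w\leq2^\alpha+C\|w_y\|_{L^2}$. We use this with (\ref{b2}) for $t\geq t_\e$, and (\ref{b3}) for $t\leq t_\e$, taking $\e=\frac18$. Since $W_n(n)=n^\alpha\to\infty$, we obtain
\begin{equation}\label{b4}
\rho_n\leq C\quad\mbox{on }\R^+\times\R,\qquad\mbox{and then}\qquad\|\rho_n(t)-1\|_{L^2}\leq C .
\end{equation}

\subsubsection*{Estimates of $L^1$ type when $\gamma\geq\alpha$}
We need a truncated form of the $L^1$ estimate of \cite{H}. We have $p_y=\frac{\gamma r^\gamma}{\mu_n(r)}(v-u)$, and by (\ref{b4}) the coefficient is at most a constant $L_0$. Thus
\begin{equation}\label{py}
|p_y|\leq L_0(|u|+|v|).
\end{equation}
For $\ell>0$ let $\ell(t)=\ell e^{2L_0t}$ and $j=(|u|-\ell(t))_++(|v|-\ell(t))_+$. Then $|p_y|-\ell'(t)\leq L_0j$. The equations for $u$ and $v$, with Kato's inequality for the viscous term, give $\frac d{dt}\int j\,dy\leq2L_0\int j\,dy$. So
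\begin{equation}\label{b5}
\int j(t,y)\,dy\leq e^{2L_0t}\int j(0,y)\,dy .
\end{equation}
Letting $\ell\to0$, we get $\|u(t)\|_{L^1}+\|v(t)\|_{L^1}\leq e^{2L_0t}(\|u(0)\|_{L^1}+\|v(0)\|_{L^1})$.

\subsection{Compactness}
We return to the variable $x$. Let $\hat\rho_n=\max(\rho_n,\frac1n)$. Then
\begin{equation}\label{hat}
\p_x\hat\rho_n^\alpha=1_{\{\rho_n>1/n\}}\,\rho_n(v_n-u_n),
\end{equation}
and by (\ref{b1}) the right-hand side differs from $\rho_n(v_n-u_n)$ by $O(n^{-1/2})$ in $L^2(0,T;L^2)$. By (\ref{b2}), the functions $\hat\rho_n(t,\cdot)$, $t\geq t_0>0$, have a common modulus of continuity. By the mass equation, $\eta_\delta*\rho_n$ is equicontinuous in $(t,x)$ for each $\delta$. Hence, along a subsequence, $\rho_n\to\rho$ locally uniformly on $(0,\infty)\times\R$.

We may assume that $\sqrt{\rho_n}\,u_n$ and $\sqrt{\rho_n}\,v_n$ converge weakly in $L^2(0,T;L^2)$ for every $T$. Define $u$ and $v$ by dividing the limits by $\sqrt\rho$ on $\{\rho>0\}$, and by $0$ elsewhere. Then $\rho_nu_n\rightharpoonup\rho u$ and $\rho_nv_n\rightharpoonup\rho v$. The mass equation passes to the limit, and (\ref{hat}) gives $\p_x\rho^\alpha=\rho(v-u)$. Note that
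$$\int p_yw_y\,dy\geq c\int|\p_x\hat\rho_n^{\frac{\gamma+\alpha-1}2}|^2dx,\qquad\int\nu u_y^2\,dy=\int\mu_n(\rho_n)|\p_xu_n|^2dx,$$
and that $u_n\rightharpoonup u$ in $L^2$ on compact subsets of $\{\rho>0\}$. So (a), (b), (\ref{est}) and (iii) follow from the uniform estimates by lower semicontinuity. Assertion (i) follows from Lemma \ref{lreg}, and (ii) from (\ref{b3}) with $\e=w_-/6$.

It remains to prove the momentum equation. By Lemma \ref{leq} it is enough to prove (\ref{pot}), so we need no strong convergence of $\sqrt{\rho_n}\,u_n$. The last equation in (\ref{lag}) says that
\begin{equation}\label{potn}
\rho_nv_n=\p_x\Big[V_0^n(Y_n(t,x))-\int_0^tr_n^\gamma(s,Y_n(t,x))\,ds\Big].
\end{equation}
The $Y_n$ are locally uniformly bounded. For each $t\geq0$, the functions $Y_n(t,\cdot)$ are uniformly Lipschitz and converge to $Y(t,\cdot)$ in distributions, hence locally uniformly. The $V_0^n$ are uniformly H\"older continuous, and
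$$V_0^n(Y_n(0,x))=\int_0^x\rho_0^nv_0^n\longrightarrow\int_0^x\rho_0v_0=V_0(Y(0,x)),$$
so $V_0^n\to V_0$ locally uniformly. Finally let $s>0$ and $y_n\to y$. The points $x_n=X_n(s,y_n)$ are bounded, and each of their limit points $x$ satisfies $Y(s,x)=y$. Hence $r_n(s,y_n)=\rho_n(s,x_n)\to r(s,y)$. By dominated convergence, (\ref{potn}) tends to (\ref{pot}). This proves Theorem \ref{thE}.\hfill$\Box$

\section{Proof of Theorem \ref{thU}}\label{sU}
In this section the solutions are arbitrary weak solutions on $[0,T]$. We write $p=\cP(w)$, with $\cP(w)=w^{\gamma/\alpha}$. We use the following elementary maximum principle.

\begin{lemma}\label{lmax}
Let $G\in C([0,T]\times\R)$ be differentiable in $t$ for $t>0$, with $G(0,\cdot)\leq0$ and $\limsup_{|y|\to\infty}\sup_tG(t,y)\leq0$. Let $f\geq0$ be bounded and nondecreasing. Suppose that $\p_tG(t,y)\leq f(t)$ whenever $t>0$ and $G(t,\cdot)$ has a positive maximum at $y$. Then $G(t,y)\leq\int_0^tf$.
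\end{lemma}
\begin{proof}
Approximating $f$ from above, we may assume that it is continuous. If $G-\int_0^tf-\e t$ took a positive value for some $\e>0$, it would have a positive maximum at a point with $t>0$. At this point $\p_tG\geq f(t)+\e$, contrary to the hypothesis.
\end{proof}

\subsubsection*{A one-sided estimate along the trajectories}
\begin{proposition}\label{pAB}
Assume that $\gamma\geq\alpha$, or that $\rho$ is bounded away from zero. There is $K>0$ such that, for every $y$, the function $t\mapsto w(t,y)+K\log t$ is nondecreasing on $(0,T]$.
\end{proposition}
For smooth solutions this says that $\mu(\rho)\p_xu\leq K/t$.

\medskip
\begin{proof}
The function $\cP$ is increasing, and it is Lipschitz with some constant $L$ on the range of $w$. Fix $0<h\leq\frac12$ and let
$$\omega(t)=\sup\{w(s_1,y)-w(s_2,y):\ y\in\R,\ 0<(1-h)s_2\leq s_1\leq s_2\leq t\}.$$
This function is nonnegative, bounded and nondecreasing. We shall show that $\omega\leq Kh$. Below, $C$ depends only on $\alpha$, $\gamma$, $T$ and $\|\rho\|_{L^\infty}$.

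Let $1-h\leq k<1$ and $0<\lambda<1$. Put $k_\lambda=\lambda k+1-\lambda$ and $c=\lambda(1-\lambda)(1-k)$. For a function $f$ of time, set
$$Df(t)=\lambda f(kt)+(1-\lambda)f(t)-f(k_\lambda t).$$
Denote by $\langle\cdot\rangle_-$ and $\langle\cdot\rangle_+$ the mean values over $[kt,k_\lambda t]$ and $[k_\lambda t,t]$. For $f\in C^1((0,T])$,
\begin{equation}\label{D}
Df(t)=ct\big(\langle f'\rangle_+-\langle f'\rangle_-\big),\qquad(Df)'(t)=\frac1tD(sf')(t).
\end{equation}
Let $G=D\Psi=-DA$. Then $G(0,\cdot)=0$, and by (\ref{inf}) the condition at infinity of Lemma \ref{lmax} holds. We have
$$\p_tG=-\frac1tD(sw)-\frac1tD(sQ).$$

\emph{The viscous term.} Suppose that $G(t,\cdot)$ has a maximum at $y$. Let $r_1,r_2,r_3$ be the values of $r(\cdot,y)$ at the times $kt$, $t$, $k_\lambda t$, and let $w_i=r_i^\alpha$. Then
$$-\frac1tD(sw)=k_\lambda w_3-\lambda kw_1-(1-\lambda)w_2 .$$
This is nonpositive if $r_3=0$. Otherwise (\ref{touch}) shows that $r_1,r_2>0$. With $z=k^{1/(1+\alpha)}\in[k,1]$, H\"older's inequality and (\ref{touch}) give
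$$(\lambda z+1-\lambda)^{1+\alpha}\leq\big(\lambda kw_1+(1-\lambda)w_2\big)\Big(\frac\lambda{r_1}+\frac{1-\lambda}{r_2}\Big)^\alpha\leq\frac{\lambda kw_1+(1-\lambda)w_2}{w_3}.$$
The function $s^{1+\alpha}$ is convex and $C^2$ on $[\frac12,1]$, so in both cases
$$-\frac1tD(sw)\leq w_3\big[\lambda z^{1+\alpha}+1-\lambda-(\lambda z+1-\lambda)^{1+\alpha}\big]\leq C\lambda(1-\lambda)(1-z)^2\leq Cch .$$

\emph{The pressure term.} We have $\p_s(sQ)=Q+sp$. Let $kt\leq s_1\leq s_2\leq t$. Since $p\geq0$ and $Q$ is nondecreasing in time,
$$(Q+sp)(s_1)-(Q+sp)(s_2)\leq s_1(p(s_1)-p(s_2))\leq tL\,\omega(t).$$
By (\ref{D}), $-\frac1tD(sQ)\leq ctL\,\omega(t)$ at every point.

\emph{Conclusion.} Lemma \ref{lmax} gives $G(t,y)\leq ct\,\Omega(t)$, where $\Omega(t)=Ch+L\int_0^t\omega$. By (\ref{D}) this means that
$$\langle\p_tA\rangle_--\langle\p_tA\rangle_+\leq\Omega(t)\qquad\mbox{for every }y .$$
Let $M$ be the mean value of the continuous function $\p_tA(\cdot,y)$ over $[kt,t]$. Letting $\lambda\to1$ gives $\p_tA(kt,y)-M\leq\Omega(t)$, and letting $\lambda\to0$ gives $M-\p_tA(t,y)\leq\Omega(t)$. We add these and recall that $\p_tA=w+Q$:
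$$w(kt,y)-w(t,y)\leq2\Omega(t)+Q(t,y)-Q(kt,y)\leq Ch+2L\int_0^t\omega .$$
This holds for all $k\in[1-h,1]$, $t$ and $y$, so $\omega(t)\leq Ch+2L\int_0^t\omega$. By Gronwall's lemma, $\omega\leq Kh$ with $K$ independent of $h$. For $\frac12s_2\leq s_1<s_2$, the choice $h=1-s_1/s_2$ gives $w(s_1,y)-w(s_2,y)\leq K\log(s_2/s_1)$, and the proposition follows.
\end{proof}

\subsubsection*{Comparison of two solutions}
Consider two solutions as in Theorem \ref{thU}, now labelled by the indices $1$ and $2$. They have the same $X(0,\cdot)$ and the same $V_0$. Under each of the hypotheses of the theorem, Proposition \ref{pAB} applies to both, and $\cP$ is $C^2$ on a compact interval containing the values of $w_1$ and $w_2$. On this interval $\cP'$ is monotone and $0\leq\cP'\leq L$. Set
$$Z(t)=\sup_{s\leq t,\ y\in\R}|Q_1-Q_2|(s,y)<\infty .$$

The function $G=\Psi_1-\Psi_2=A_2-A_1$ vanishes at $t=0$, and it tends to zero at infinity by (\ref{inf}). At a maximum of $G(t,\cdot)$, inequality (\ref{touch}) with $f_1=f_2=\Psi_1(t,\cdot)$ and $f_3=\Psi_2(t,\cdot)$ gives $w_2\leq w_1$. At such a point
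$$\p_tG=w_2-w_1+Q_2-Q_1\leq Z(t).$$
Lemma \ref{lmax} and symmetry give $|A_1-A_2|\leq\int_0^tZ$. Hence, for every $y$, the function $\Delta(t)=\int_0^t(w_1-w_2)(s,y)\,ds$ satisfies
\begin{equation}\label{Del}
|\Delta(t)|\leq I(t):=2\int_0^tZ,\qquad\mbox{and}\qquad I(t)\leq2tZ(t).
\end{equation}

\subsubsection*{Control of the pressure}
Fix $y$ and write $p_1-p_2=b\,(w_1-w_2)$, where
$$b(s)=\int_0^1\cP'\big(\theta w_1(s,y)+(1-\theta)w_2(s,y)\big)d\theta\in[0,L].$$
The function $b$ is continuous on $(0,T]$. Take the sign $+$ if $\cP'$ is nondecreasing and the sign $-$ otherwise. Since $\cP'$ is Lipschitz, Proposition \ref{pAB} shows that $\pm b+K'\log s$ is nondecreasing, for some $K'$ independent of $y$. So $b$ has locally bounded variation, and as measures
$$|db|\leq\pm db+2K'\frac{ds}s .$$
Since $I$ is nondecreasing and $0\leq b\leq L$, an integration by parts gives $|\int_\e^tI\,db|\leq LI(t)$. Using (\ref{Del}), we obtain
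\begin{align*}
|Q_1-Q_2|(t,y)&=\lim_{\e\to0}\Big|b(t)\Delta(t)-b(\e)\Delta(\e)-\int_\e^t\Delta\,db\Big|\\
&\leq2LI(t)+2K'\int_0^t\frac{I(s)}s\,ds\leq4(L+K')\int_0^tZ .
\end{align*}
Thus $Z(t)\leq4(L+K')\int_0^tZ$, and $Z=0$ by Gronwall's lemma. It follows that $\Psi_1=\Psi_2$, hence $X_1=X_2$ by Lemma \ref{lPsi}, and so $Y_1=Y_2$. Since $\rho=\p_xY$ and $\rho u=-\p_tY$, Theorem \ref{thU} is proved.\hfill$\Box$

\section{Proof of Theorem \ref{thV}}\label{sV}
An interval of vacuum is a jump of $X(t,\cdot)$, that is, a corner of $\Psi(t,\cdot)$. We force a corner at $y=0$ by means of a barrier.

\subsubsection*{Choice of the data}
If $q<\infty$, fix $\kappa$ with $1-\frac1q<\kappa<\min(\alpha,1)$. If $q=\infty$, take $\kappa=1$. In both cases $\frac12<\kappa\leq1$ and $\kappa<\alpha$. Let $g:\R\to[0,1]$ be even, smooth and positive away from $0$, with $g=|y|^\kappa$ for $|y|\leq\frac12$ and $g=1$ for $|y|\geq1$. Then $g'\in L^2\cap L^q$ and $g^{-1/\alpha}\in L^1_{loc}$. Let $\zeta\in C_c^\infty((-1,1))$ be even, with $0\leq\zeta\leq1$ and $\zeta=1$ near $0$. For $0<\e<\frac12$ put $\zeta_\e(y)=\zeta(y/\e)$, and define the data in the mass coordinate by
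$$w_0=g+3(g+\e)\zeta_\e,\qquad V_0=4g,\qquad\tilde v_0=V_0',\qquad\tilde u_0=(V_0-w_0)' .$$
They are carried to the variable $x$ by $X(0,y)=\int_0^yw_0^{-1/\alpha}$ and $\rho_0(X(0,y))=w_0(y)^{1/\alpha}$. Clearly $\inf\rho_0>0$, and $\rho_0-1\in W^{1,q}$ has compact support. The function $V_0-w_0=3g(1-\zeta_\e)-3\e\zeta_\e$ is smooth, and it is constant near $0$ and for $|y|\geq1$. So $u_0\in C_c^\infty(\R)$. Uniformly in $\e$,
\begin{equation}\label{cusp}
|\tilde u_0(y)|+|\tilde v_0(y)|\leq C_0|y|^{\kappa-1}1_{\{|y|\leq1\}} .
\end{equation}
The support of $\rho_0-1$ has length at most $\int_{-1}^1g^{-1/\alpha}$, so the norms in (\ref{data}) are also bounded uniformly in $\e$.

We apply the construction of Section \ref{sE} with $(\rho_0^n,u_0^n)=(\rho_0,u_0)$, since these data need no regularization. We get a global weak solution, and the constants in (\ref{b4}), (\ref{py}) and (\ref{b5}) do not depend on $\e$.

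\subsubsection*{The pressure near the origin}
Fix $y\neq0$ and use (\ref{b5}) with $\ell=C_0|y|^{\kappa-1}$. By (\ref{cusp}), $j(0,\cdot)$ is supported in $[-|y|,|y|]$ and its integral is at most $C|y|^\kappa$. By (\ref{py}), the approximate solutions satisfy, for $t\leq1$,
$$|p(t,y)-p(t,0)|\leq L_0\Big(2|y|\,\ell(t)+\int j(t,\cdot)\Big)\leq C|y|^\kappa .$$
This bound passes to the limit. Since $p$ is bounded and $\min(|y|^\kappa,1)\leq Cg(y)$, there is $C_1$ independent of $\e$ such that
\begin{equation}\label{Qg}
|Q(t,y)-Q(t,0)|\leq C_1t\,g(y)\qquad\mbox{for }t\leq1,\ y\in\R .
\end{equation}

\subsubsection*{The barrier}
Define $\Sigma\geq0$ by $\Sigma''=g^{-1/\alpha}$ and $\Sigma(0)=\Sigma'(0)=0$, and let $d=\int_0^\e g^{-1/\alpha}$. Since $w_0=g$ for $|y|\geq\e$, we have $\Sigma-\Psi(0,\cdot)\leq d|y|$. Let $\chi$ be compactly supported and smooth away from $0$, with $0\leq\chi\leq g$ and $\chi=|y|$ near $0$. Choose $t_2\in(0,1]$, independent of $\e$, such that
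$$C_1t_2\leq1,\qquad t_2\sup_{y\neq0}|\chi''|\leq1-2^{-1/\alpha}.$$
Then choose $\e$ so small that $t_1:=2d<t_2$. On $[0,t_2]\times\R$ consider
$$G(t,y)=\Sigma(y)+t\chi(y)-2d|y|-\Psi(t,y)+\Psi(t,0).$$
We have $G(0,\cdot)\leq0$ and $G(t,0)=0$. Since $\Psi-\Psi(0,\cdot)$ is bounded, $G\to-\infty$ as $|y|\to\infty$, uniformly in $t$.

Suppose that $G(t,\cdot)$ has a positive maximum at $y$. Then $y\neq0$. If $r(t,y)>0$, the function $G(t,\cdot)$ is $C^2$ near $y$, and since $g\leq1$,
$$\frac1{r(t,y)}\geq g^{-1/\alpha}+t\chi''\geq(2g)^{-1/\alpha}.$$
So $w(t,y)\leq2g(y)$, and this is also true if $r(t,y)=0$. With (\ref{Qg}) and $w(t,0)\geq0$ we find
$$\p_tG=\chi-4g+Q(t,y)-Q(t,0)+w(t,y)-w(t,0)\leq g-4g+g+2g=0 .$$
Lemma \ref{lmax} gives $G\leq0$. Hence $\Psi(t,y)-\Psi(t,0)\geq(t-t_1)|y|$ for $y$ near $0$. By convexity, $X(t,y)\geq t-t_1$ for $y>0$ and $X(t,y)\leq-(t-t_1)$ for $y<0$. For $t_1<t\leq t_2$ this means that $Y(t,x)=0$ for $|x|<t-t_1$. So $\rho$ vanishes on this set and, by continuity, on its closure.

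Finally, by Theorem \ref{thE}(ii) and Lemma \ref{lreg}, the function $t\mapsto\inf\rho(t,\cdot)$ is bounded away from zero near $t=0$ and is continuous for $t>0$. Let $t^*\leq t_1$ be its first zero. Suppose that another weak solution with the same data had density at least $c>0$ on $[0,t_2]\times\R$. By the last assertion of Theorem \ref{thU}, it would coincide with ours on $[0,T]$ for every $T<t^*$. Then $\inf\rho(t^*,\cdot)\geq c$, which is false. This proves Theorem \ref{thV}.\hfill$\Box$

\end{document}
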